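\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Kum}{\mathcal K}
\newcommand{\sym}{\mathfrak S}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\gys}{\operatorname{gys}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
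\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title{Weil-\'etale cohomology and the Lefschetz standard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the standard conjecture of Lefschetz type over the algebraic closure of a finite field, we show that the Weil-\'etale cohomology of $\Z(n)$ on a given smooth projective variety is finitely generated if and only if Tate's conjecture on the order of the pole at $s=n$ holds for that variety. We deduce this from the finite dimensionality of Chow motives over finite fields, which we prove under the same assumption by means of Hecke eigensheaves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of pure dimension $d$ over a finite field $\F_q$ of characteristic $p$, and let $n\geq 0$. Lichtenbaum conjectured that the Weil-\'etale cohomology groups $H^i_W(X,\Z(n))$ are finitely generated for all $i$. In \cite{weil}, Geisser calls this statement $L(X,n)$ and compares it with two others. Kahn's conjecture $K(X,n)$ says that
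$$H^i_W(X,\Z(n))\otimes\Z_{l'}\longrightarrow H^i_{cont}(X,\Z_{l'}(n))$$
is bijective for all $i$ and all primes $l'$, including $p$. The statement $T(X,n)$ has three parts, in which $\hat G=\Gal(\bar\F_q/\F_q)$:
\begin{enumerate}
\item the map $\CH^n(X)\otimes\Q_{l'}\to H^{2n}_{cont}(\bar X,\Q_{l'}(n))^{\hat G}$ is surjective for all $l'$;
\item $H^{2n}_{cont}(\bar X,\Q_{l'}(n))$ is semi-simple at the eigenvalue $1$ for all $l'$;
\item rational and numerical equivalence agree on $\CH^n(X)_\Q$.
\end{enumerate}
According to \cite[Thm. 8.4]{weil},
$$K(X,n)+K(X,d-n)\Rightarrow L(X,n)\Rightarrow K(X,n)\Rightarrow T(X,n),$$
and $T$ for all varieties and all weights implies $K$ and $L$. This converse does not apply to one variety at a time, and it requires a hypothesis on rational equivalence. We show that both restrictions disappear if one assumes the standard conjecture of Lefschetz type.

Fix a prime $l\neq p$. We write $B$ for the statement that, for every smooth projective variety over $\bar\F_q$, the inverses of the hard Lefschetz isomorphisms in $l$-adic cohomology are induced by algebraic cycles. This only concerns homological equivalence. It follows from part (1) for all varieties at the prime $l$, and it also follows from part (3) for all varieties \cite{kleiman,tate}. Let $\rho_n$ be the order of the pole of $\zeta(X,s)$ at $s=n$, and let $P(X,n)$ be Tate's conjecture that $\rho_n$ is the rank of $\CH^n(X)$ modulo numerical equivalence.

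\begin{theorem}\label{main}
Assume $B$. Then for every $X$ and every $n$ the following statements are equivalent:

a) $P(X,n)$;

b) $T(X,n)$;

c) $K(X,n)$;

d) $L(X,n)$;

e) the $l$-primary part of the torsion group $H^{2n+2}_W(X,\Z(n))$ is finite.
\end{theorem}

For example, $B$ alone implies $L(X,n)$ if $\zeta(X,s)$ has no pole at $s=n$, if $n\geq d$, or if $X$ is a complete intersection of odd dimension. Under $B$, both special value formulas of \cite[Thm. 9.1]{weil} hold as soon as $P(X,n)$ does. Most of the paper is devoted to the following result, from which Theorem \ref{main} is deduced.

\begin{theorem}\label{findim}
Assume $B$. Then the Chow motive of every smooth projective variety over a finite field of characteristic $p$ is finite dimensional in the sense of Kimura and O'Sullivan.
\end{theorem}

We have not been able to remove the hypothesis $B$. Without it, the implication b) $\Rightarrow$ d) for $n=d$ would already be Parshin's conjecture for higher Chow groups of zero-cycles. Unconditionally we only obtain the following.

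\begin{prop}\label{uncond}
Let $2n\leq d$. If $K(X,n)$ holds at the single prime $l$, then $L(X,n)$ holds. In particular, $K(X,n)$ and $L(X,n)$ are equivalent.
\end{prop}

To prove Theorem \ref{findim}, we consider a motive $V$ cut out of a general family of cyclic covers of $X$ over a curve $S$. At the generic point of $S^k$, the motive $V^{\boxtimes k}$ has only scalar endomorphisms. The geometric Langlands correspondence shows that its realization also occurs in a motive built from $k$ modifications of vector bundles of bounded rank. For large $k$, the alternating part of this second motive vanishes where all $k$ points coincide. Conjecture $B$ provides morphisms in both directions, and we conclude that $V$ is finite dimensional. By degenerating the cover we get a relation on the complement of an ample divisor in $X$. The contribution of the divisor is then removed using the eigenvalues of Frobenius.

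The passage from finite dimensionality and Tate's conjecture to finite generation is due to Kahn \cite{kahn}, following Soul\'e \cite{soule} and Geisser \cite{geisser98}; see also Jannsen \cite{jannsen}. Kahn applies it to varieties of abelian type. Together with the recent proof of the Hodge conjecture for CM abelian varieties \cite{openai} and work of Milne, it settles the case of abelian varieties \cite{milne26}. For general varieties, Balkan and Schreieder \cite{bs} expressed the conjunction of the three parts of $T$ as the vanishing of a birational invariant. To our knowledge, the derivations of finite dimensionality in the literature all assume a conjecture on rational equivalence, see \cite{andrebourbaki}. A proof of the Tate and Parshin conjectures is claimed in the preprint \cite{sun}; we have not verified it and do not use it.

Several steps below adapt known ideas. Proposition \ref{fixed} is a variant of Andr\'e's deformation principle \cite{andre}, and Lemma \ref{schur} uses Voisin's method of spreading out cycles on a fibered square \cite{voisin}. Ayoub \cite{ayoubvan} used degenerations to reduce finiteness questions for motives to hypersurfaces. Our use of Deligne's theorem on greatest common divisors is modeled on Gabber \cite{gabber}.

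\section{Pure motives}

In Sections 2--5, ground fields are perfect and contain $\bar\F_q$, varieties are quasi-projective, and motives and Chow groups have coefficients in $\bar\Q\subset\bar\Q_l$. We ignore Tate twists of $l$-adic sheaves.

Let $\DM(S)$ be the category of constructible Beilinson motives over $S$ \cite{cd}. It has the six operations, and an $l$-adic realization $M\mapsto M_l$ which commutes with them \cite{ayoub,cdetale}. If $f:Y\to S$ is projective and $Y$ is smooth over the ground field, we put $h(Y/S)=f_*\one$. A motive is \emph{pure} if it is a direct summand of a finite sum of motives $h(Y/S)(a)[2a]$. Pure motives form the heart of a weight structure \cite{hebert,bondarko}. Over a field, they are the Chow motives over the perfect closure. We use the following standard facts.

\begin{enumerate}
\item[(M1)] For equidimensional $Y'$ we have
$$\Hom(h(Y/S),h(Y'/S)(a)[2a])=\CH_{\dim Y'-a}(Y\times_SY').$$
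This is compatible with restriction to open subsets, and the direct image along a finite map $S\to S'$ is the push-forward of cycles \cite{ch,jin}. In particular, if $S$ is integral, then every morphism between the generic fibers of two pure motives extends to $S$.
\item[(M2)] Purity is local for the Zariski topology, and it is preserved by projective direct images \cite{hebert,bondarko}.
\item[(M3)] The pure motives generate $\DM(S)$ as a thick subcategory. If $Y'\to Y$ is a projective alteration of smooth varieties, then $h(Y/S)$ is a direct summand of $h(Y'/S)$ \cite{cd}.
\item[(M4)] A motive vanishes if its fibers at all geometric points vanish \cite{cd}.
\item[(M5)] Let $S$ be open in an affine space and $Y\to S$ be smooth. A cycle class on $Y$ which vanishes on the generic fiber vanishes on the fiber over every rational point. (Restrict to a general line through the point, and apply \cite[\S20.3]{fulton}.)
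\end{enumerate}

For the rest of this section the ground field is algebraically closed. We call an $l$-adic complex on $S$ \emph{geometric} if every simple constituent of its perverse cohomology sheaves is, up to shift, a direct summand of some $h(Y/S)_l$.

\begin{lemma}\label{geometric}
a) Geometric complexes are stable under the six operations and under taking perverse subquotients. Hence they are stable under intermediate extension and Fourier transformation.

b) Let $\phi:S'\to S$ be smooth and $\mathcal P$ a simple perverse sheaf on $S$. If $\phi^*\mathcal P$ is non-zero and geometric, then $\mathcal P$ is geometric.
\end{lemma}

\begin{proof}
a) By the decomposition theorem \cite[5.4, 6.2]{bbd}, the geometric complexes form the thick subcategory generated by the $h(Y/S)_l$. By (M3), this is the thick subcategory generated by all realizations, so it is stable under the six operations. Stability under subquotients holds by definition, and the Artin--Schreier sheaf is geometric.

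b) Write $\mathcal P$ as the intermediate extension of a local system $\mathcal F$ on a smooth locally closed subvariety $j:Z\to S$. After shrinking $Z$, some finite \'etale cover $Z'\to Z$ lifts to $S'$. Then $\mathcal F$ is a summand of the direct image of the geometric sheaf $\mathcal F|_{Z'}$, and $\mathcal P$ is a constituent of $j_!\mathcal F$.
\end{proof}

Let $m$ be a power of $l$ and $\chi:\mu_m\to\bar\Q^\times$ an injective character. For a unit $g$ on $S$, the \emph{Kummer motive} $\Kum(g)$ is the $\chi$-part of the motive of the cover $y^m=g$. Its realization is trivial modulo the maximal ideal of $\bar\Z_l$. Therefore tensoring with it does not change Euler characteristics with compact support.

\begin{lemma}\label{integrate}
Let $\Sigma$ and $D$ be smooth varieties, $W$ a direct summand of some $h(Y/\Sigma\times D)$, and $\mathcal A\neq0$ a perverse sheaf on $D$. Then there are an open subset $D'\subseteq D$ and a Kummer motive $\Kum$ on $D'$ such that $R\Gamma_c(D',\mathcal A\otimes\Kum_l)\neq0$, and such that $\mathrm{pr}_!(W\otimes\Kum)$ is pure for the projection $\mathrm{pr}:\Sigma\times D'\to\Sigma$.
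\end{lemma}

\begin{proof}
The open subsets of $D$ which admit a closed embedding into a torus form a basis of the topology, and this basis is stable under finite intersections. Suppose that the Euler characteristic with compact support of $\mathcal A$ vanishes on all of them. By additivity it then vanishes on all open subsets, hence at all closed points. This is false at a general point of the support of $\mathcal A$. So we find an open subset $D'$, closed in some $\G_m^N$, on which the first assertion holds for every Kummer motive.

Replace $Y$ by its part over $D'$. By de Jong's theorem \cite{dejong} and (M3), we may assume that $Y$ is the complement of a strict normal crossing divisor $\bigcup E_i$ in a smooth variety $\bar Y$ which is projective over $\Sigma$. Since $Y\to\Sigma\times\G_m^N$ is proper, for each $i$ some coordinate of $\G_m^N$ has non-zero order along $E_i$. Choose a monomial $g$ whose orders $a_i$ along the $E_i$ are all non-zero, and a power $m$ of $l$ which divides none of them. Let $\Kum=\Kum(g)$.

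By the projection formula and (M2), it suffices to show that $j_!\Kum$ is locally pure, where $j:Y\to\bar Y$ is the inclusion. Locally $g=u\prod x_i^{a_i}$, with $u$ a unit and $x_i$ an equation of $E_i$. Adjoining $m$th roots of $u$ and of the $x_i$ gives a smooth finite cover with an action of a power of $\mu_m$. Consider the part of its motive which belongs to the character $\chi(\zeta_0\prod\zeta_i^{a_i})$. It restricts to $\Kum$ on $Y$. It vanishes on $E_i$, because the $i$th copy of $\mu_m$ fixes the fibers over $E_i$ and $\chi^{a_i}\neq1$. Hence this pure motive is $j_!\Kum$.
\end{proof}

\section{Invariant classes}

Conjecture $B$ implies that the K\"unneth projectors are algebraic. It also implies that, for every ample class, the lowering operator of the associated $\mathfrak{sl}_2$-triple is algebraic \cite{kleiman}. We are not assuming that homological and numerical equivalence agree. The following proposition serves as a substitute.

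\begin{prop}\label{fixed}
Assume $B$. Let $K$ be an algebraically closed field of characteristic $p$, and $F$ a finitely generated extension of $K$. Let $Z$ be a pure motive over $F$ such that $H^*(Z_l)$ contains a non-zero vector fixed by $\Gal(\bar F/F)$. Then there is a Chow motive $N$ over $K$ such that $\one$ is a direct summand of $Z\otimes N_F$.
\end{prop}

\begin{proof}
Choose a projective variety $T$ with function field $F$, and let $a$ be its dimension. By de Jong's theorem and (M3), we may assume, after a twist, that $Z$ is the image of an idempotent $\theta$ of the generic fiber $M_F$ of $M=h(Y/T)$. Here $Y$ is smooth and projective over $K$, of pure dimension $D$. Let $\pi$ be the structure map of $T$, so that $\pi_*M=h(Y)$. The adjunctions $\pi^*\pi_*M\to M\to\pi^!\pi_*M$ give morphisms
$$\res:h(Y)_F\to M_F,\qquad \gys:M_F\to h(Y)_F(a)[2a].$$

Choose a decomposition $M_l[D]\cong\bigoplus_i\mathcal P_i[-i]$ with semi-simple perverse sheaves $\mathcal P_i$, and put
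$$H^{i,j}=H^j(T,\mathcal P_i)\subseteq H^{D+i+j}(Y).$$
These groups vanish for $|j|>a$. The generic stalk of $\mathcal P_i$ is the semi-simple Galois module $P_i=H^{D+i-a}(M_{F,l})$. The map $\res$ identifies $H^{i,-a}$ with the invariants of $P_i$, and it is zero on $H^{i,j}$ for $j\neq-a$. Dually, $\gys$ maps $P_i$ onto $H^{i,a}$ and identifies this group with the coinvariants. In particular,
\begin{equation}\label{invariant}
\theta\circ\res:h(Y)_F\to Z\quad\text{has non-zero realization.}
\end{equation}

We first treat the case $K=\bar\F_q$. Let $\xi$ be an ample class on $Y$, and $\eta$ the pull-back of an ample class on $T$. Then $\eta$ has bidegree $(0,2)$. Since there are no negative Ext groups between perverse sheaves, $\xi=\sum_{b\geq0}\xi_b$ with $\xi_b$ of bidegree $(2-b,b)$. The operators $\eta$ and $\xi_0$ commute, and by \cite[5.4.10]{bbd} the maps
$$\eta^j:H^{i,-j}\to H^{i,j},\qquad \xi_0^i:H^{-i,j}\to H^{i,j}$$
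are bijective for $j\geq0$ and $i\geq0$, respectively. So $\eta$ and $\xi_0$ belong to commuting $\mathfrak{sl}_2$-triples, whose lowering operators we call $\Lambda_\eta$ and $\Lambda_{\xi_0}$. It follows that
$$\eta+\sum_bu^b\xi_b$$
satisfies hard Lefschetz for the total degree when $u=0$. Its lowering operator $\Lambda(u)$ is therefore a rational function of $u$ which is regular at $0$, and $\Lambda(0)=\Lambda_\eta+\Lambda_{\xi_0}$.

Choose $i$ such that $\theta P_i$ has non-zero invariants, and consider the rational function
$$\tau(u)=\tr\big(\theta\circ\res\circ\Lambda(u)^a\circ\gys\mid P_i\big).$$
Only the summands of $\mathcal P_i$ isomorphic to the intersection complex of $T$ contribute to $H^{i,\pm a}$. Hence $\gys\circ\res:H^{i,-a}\to H^{i,a}$ is a non-zero multiple of $\eta^a$. The component of $\Lambda(0)^a$ from $H^{i,a}$ to $H^{i,-a}$ is $\Lambda_\eta^a$, which is a non-zero multiple of the inverse of $\eta^a$. Thus $\res\circ\Lambda(0)^a\circ\gys$ is a non-zero multiple of the projector of $P_i$ onto its invariants, and $\tau(0)\neq0$.

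Choose a positive integer $t$ with $\tau(1/t)\neq0$, and let $\Lambda_t$ be the lowering operator of the ample class $\xi+t^2\eta$. If $\delta_t$ acts on $H^{i,j}$ by $t^j$, then
$$\delta_t^{-1}(\xi+t^2\eta)\delta_t=\eta+\sum_bt^{-b}\xi_b,
\qquad\text{hence}\qquad \delta_t^{-1}\Lambda_t\delta_t=\Lambda(1/t).$$
By $B$ there is a morphism $\lambda:h(Y)(a)[2a]\to h(Y)$ which acts as $\Lambda_t^a$ on $H^{D+i+a}(Y)$ and as zero in the other degrees. The endomorphism $\theta\circ\res\circ\lambda\circ\gys\circ\theta$ of $Z$ has trace $\pm t^{-2a}\tau(1/t)\neq0$, and it factors through $h(Y)_F$. By adjunction we get morphisms $\one\to Z\otimes h(Y)_F^\vee\to\one$ whose composition is this trace. This proves the proposition for $K=\bar\F_q$.

For general $K$, \eqref{invariant} gives a morphism $\one\to Z'=Z\otimes h(Y)_F^\vee$ with non-zero realization. The Chow motive $Z'$ and this morphism are defined over a subfield $F_0$ of the perfect closure of $F$ which is finitely generated over $\bar\F_q$. The case already treated applies to $Z'$ over $F_0$. It gives a Chow motive $N'$ over $\bar\F_q$ such that $\one$ is a direct summand of $Z'\otimes N'$. We take $N=h(Y)^\vee\otimes N'_K$.
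\end{proof}

\section{A family of cyclic covers}

Let $X$ be a connected smooth projective variety of dimension $d\geq2$ over $\bar\F_q$, with a very ample line bundle $\mathcal L$. The Euler characteristic of the complement of a smooth member of $|\mathcal L^m|$ is a polynomial of degree $d$ in $m$. We fix a power $m\geq3$ of $l$ which is so large that this number is non-zero, and that a general pencil in $|\mathcal L^m|$ is a Lefschetz pencil \cite[XVII 2.5]{sga7}.

We view $\Gamma=H^0(X,\mathcal L^m)$ as an affine space, and write $D_g$ for the zero scheme of $g\in\Gamma$. We call $g$ \emph{good} if $D_g$ is a divisor which is either smooth, or smooth except for one ordinary quadratic singularity. The points which are not good lie in a closed subset of codimension at least $2$. Put
$$\Y=\{(g,x,y)\mid g\in\Gamma,\ x\in X,\ y\in\mathcal L_x,\ y^m=g(x)\}.$$
This is an affine bundle over the total space of $\mathcal L$. It is smooth and projective over the open subset $\Gamma^\circ$ where $D_g$ is a smooth divisor. Let $V$ be the $\chi$-part of its motive over $\Gamma^\circ$.

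\begin{lemma}\label{schur}
For every $k$, all endomorphisms of the fiber of $V^{\boxtimes k}$ at the generic point of $\Gamma^k$ are scalars.
\end{lemma}

\begin{proof}
Let $Z=\Y\times_\Gamma\Y$, with $\mu_m$ acting on the first factor. Let $Z_\Delta$ be the part of $Z$ over the diagonal $\Delta$ of $X^2$, and $Z^\circ$ its complement. Since $\mathcal L^m$ separates points, $Z^\circ$ is an affine bundle over a vector bundle over $X^2-\Delta$. Hence, for every scheme $Z'$ of finite type, the Chow groups of $Z^\circ\times Z'$ are pulled back from $(X^2-\Delta)\times Z'$, and $\mu_m$ acts trivially on them.

We apply the localization sequence to one factor of $Z^k$ at a time. It shows that the $(\chi,\dots,\chi)$-part of $\CH_*(Z^k)$ comes from $Z_\Delta^k$. But $Z_\Delta^k$ is the union of the graphs of the elements of $\mu_m^k$ acting on $\Y^k$, and these graphs are irreducible of dimension $k\dim\Y$. So in this dimension, the $(\chi,\dots,\chi)$-part is spanned by the projector which defines $V^{\boxtimes k}$. The lemma follows because restriction to the generic fiber is surjective.
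\end{proof}

\begin{lemma}\label{monodromy}
The realization of $V$ is $\V[-d]$ for a local system $\V$ of rank $r>0$. Let $R$ be a strictly henselian discrete valuation ring, and let $g\in\Gamma(R)$ have generic point in $\Gamma^\circ$ and good special point. Then the inertia group acts on the generic fiber of $g^*\V$ through $\det\V$.
\end{lemma}

\begin{proof}
For $g\neq0$, let $\Kum_g$ be the rank one local system on $X-D_g$ given by the cover and $\chi$. The $\chi$-part of the cohomology of the fiber $\Y_g$ is $H^*_c(X-D_g,\Kum_g)$.

Suppose that $g$ is good. After blowing up the singular point, if there is one, the divisor of $g$ has normal crossings and multiplicities at most $2$. Since $\chi^2\neq1$, the tame sheaf $\Kum_g$ has non-trivial monodromy around each component. Therefore
$$H^*_c(X-D_g,\Kum_g)=H^*(X-D_g,\Kum_g).$$
As $X-D_g$ is affine, this group is concentrated in degree $d$. Up to sign, its dimension is the Euler characteristic of $X-D_g$. This proves the first assertion.

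The groups $H^d_c(X-D_g,\Kum_g)$ and $H^d_c(X-D_g,\Kum_g^\vee)$ are the stalks of two sheaves $\V$ and $\V'$ on $\operatorname{Spec}R$. By the above, their cup product pairing is perfect both on the special stalks $\V_0,\V'_0$ and on the generic stalks $\V_1,\V'_1$. Hence the specialization maps are injective, and
$$\V_1=\V_0\oplus(\V'_0)^\perp$$
as a representation of the inertia group, which acts trivially on $\V_0$. The vanishing cycles of an ordinary quadratic singularity have rank one \cite[XV]{sga7}. So the Euler characteristics of the two fibers of $D_g$ differ by at most one, and the second summand has dimension at most one.
\end{proof}

The local system $\V$ descends to a finite field, so $\det\V$ has finite order $c$ by \cite[1.3.4]{deligne}. We now fix
$$k>2cr,$$
and a multiple $\nu\geq k$ of $m$. Let $K$ be the perfect closure of the function field of $\Gamma^{\nu+1}$, and consider the generic polynomial
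$$g(t)=g_0+g_1t+\dots+g_\nu t^\nu:\ \A^1_K\longrightarrow\Gamma.$$
Let $S\subseteq\A^1_K$ be the inverse image of $\Gamma^\circ$. It contains the origin. We keep the notation $V$ and $\V$ for the pull-backs to $S$.

\begin{lemma}\label{curve}
a) All endomorphisms of the fiber of $V^{\boxtimes k}$ at the generic point of $S^k$ are scalars.

b) There are a connected smooth projective curve $C$ of genus at least $2$ over $\bar K$, and a finite separable map $\pi:C\to\PP^1$ of degree at most $2c$, such that $\pi^*\V$ extends to a local system on $C$.
\end{lemma}

\begin{proof}
a) Consider the map $\Gamma^{\nu+1}\times\A^k\to\Gamma^k$ which sends $(g,t_1,\dots,t_k)$ to $(g(t_1),\dots,g(t_k))$. By Lagrange interpolation, it induces a purely transcendental extension of function fields. Rational Chow groups do not change under purely transcendental or purely inseparable extensions of the base field. So the claim follows from Lemma \ref{schur}.

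b) The evaluation map $\Gamma^{\nu+1}\times\A^1\to\Gamma$ is smooth. Hence the inverse image of a subset of codimension $2$ does not dominate $\Gamma^{\nu+1}$, and $g(t)$ is good for all $t\in\bar K$. Moreover $\V$ is unramified at infinity, because $t^{-\nu}$ is an $m$th power and $t^{-\nu}g(t)$ takes the value $g_\nu\in\Gamma^\circ$ there. By Lemma \ref{monodromy}, $\V$ becomes everywhere unramified on a cover of degree at most $c$ which trivializes $\det\V$. A further double cover makes the genus at least $2$.
\end{proof}

\section{Hecke modifications}

For a curve $S$, let $\sigma:S^k\to S^{(k)}$ be the map to the symmetric power. For a character $\epsilon\in\{1,\sgn\}$ of the symmetric group $\sym_k$, put
$$a_\epsilon=\frac1{k!}\sum_w\epsilon(w)w.$$
If $M$ is a motive or a sheaf on $S$, we denote the image of $a_\epsilon$ on $\sigma_*M^{\boxtimes k}$ by $M^{(k)}_\epsilon$. Over the locus of distinct points, its pull-back to $S^k$ is $M^{\boxtimes k}$. Its fiber at a divisor $k\cdot s$ is $a_\epsilon M_s^{\otimes k}$.

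In this section the ground field is algebraically closed, and $C$ is a connected smooth projective curve of genus at least $2$. Let $\Bun$ be the stack of vector bundles of rank $r'$ on $C$. Consider the stack of chains $\mathcal M_0\subset\dots\subset\mathcal M_k$ of such bundles whose successive quotients have length one. It has a smooth map $\tilde h$ to $\Bun$, given by $\mathcal M_k$. It also has a smooth projective map $\tilde q$ to $C^k\times\Bun$, given by the supports of the quotients and by $\mathcal M_0$. Over the locus of distinct points, it carries an action of $\sym_k$.

\begin{theorem}[Frenkel--Gaitsgory--Vilonen \cite{fgv}, Gaitsgory \cite{gaitsgory}]\label{langlands}
Let $E$ be an irreducible $\bar\Q_l$-local system of rank $r'$ on $C$. There is a perverse sheaf $\Aut_E$ on $\Bun$, irreducible on every connected component, such that for all $k$ one has, up to a shift,
$$\tilde q_*\tilde h^*\Aut_E\cong E^{\boxtimes k}\boxtimes\Aut_E.$$
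This isomorphism is $\sym_k$-equivariant over the locus of distinct points.
\end{theorem}

In \cite{fgv}, the isomorphism is given for $k=1$ and the equivariance for $k=2$. The general case follows by iteration. We only use the equivariance up to a character of $\sym_k$, so the sign conventions for shifts play no role.

We also need that $\Aut_E$ is geometric in large degrees if $E$ is geometric. By this we mean that its pull-back to every smooth chart is geometric. Indeed, in large degrees $\Aut_E$ is defined in \cite{fgv} by descent. Its pull-back to an open substack of the stack of bundles with a section, which is smooth over $\Bun$, is non-zero and equal to Laumon's sheaf $\Aut'_E$. The latter is obtained from an exterior tensor power of $E$ by inverse images, a projective direct image, passage to a direct summand, extensions from open substacks, and Fourier transformations \cite{laumon,fgv}. So Lemma \ref{geometric} applies.

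\begin{prop}\label{hecke}
Let $\pi:C\to\PP^1$ be a finite map, $S\subseteq\A^1$ a non-empty open subset, and $E$ an irreducible geometric local system of rank $r'$ on $C$. If $k>r'\deg\pi$, then there is a pure motive $W$ on $S^{(k)}$ with the following properties.

a) The fiber of $W$ at $k\cdot s$ is zero for every closed point $s$ of $S$.

b) For some character $\epsilon'$ of $\sym_k$, a shift of $(\pi_*E)^{(k)}_{\epsilon'}$ is a direct summand of $W_l$ at the generic point.
\end{prop}

\begin{proof}
Put $C^\circ=\pi^{-1}(S)$, and choose a point $x_0$ of $C$ over infinity. Choose a connected quasi-compact open substack $\mathcal U_0\subset\Bun$ of large degree on which $\Aut_E$ is non-zero. Let $\mathcal U_1$ be a connected quasi-compact open substack containing $\tilde h(\tilde q^{-1}(C^k\times\mathcal U_0))$. If we add a level structure of sufficiently high order at $x_0$, these stacks become smooth quasi-projective varieties $D_0$ and $D_1$ \cite[\S3]{varshavsky}. The pull-back of $\Aut_E$ to $D_1$ is a shift of a simple geometric perverse sheaf. So a shift of it is a direct summand of $A_l$ for some $A=h(Y/D_1)$.

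Let $Q$ be the variety of pairs $\mathcal M_0\subset\mathcal M_k$ with $\mathcal M_0\in D_0$, such that $\mathcal T=\mathcal M_k/\mathcal M_0$ has length $k$ and support in $C^\circ$. Since $\mathcal M_k$ inherits the level structure, we have maps
$$h:Q\to D_1,\qquad q:Q\to S^{(k)}\times D_0,$$
and $q$ is projective. Let $\phi:\tilde Q\to Q$ be the variety of full flags in $\mathcal T$. Locally in the smooth topology, $\phi$ is the Grothendieck--Springer map for $\mathfrak{gl}_k$ \cite[\S3]{laumon}. In particular it is small, and it is an $\sym_k$-torsor over the open subset $Q'$ where $\mathcal T$ is supported at $k$ distinct points.

By smallness, the part of $\tilde Q\times_Q\tilde Q$ which lies over $Q-Q'$ has dimension less than $\dim Q$. So by (M1), restriction to $Q'$ is bijective on $\End(\phi_*\one)$. Hence $\sym_k$ acts on $\phi_*\one$, and the realization of this action is the Springer action. Let $\mathcal S$ be the image of $a_{\sgn}$.

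We claim that $\mathcal S$ vanishes at every geometric point of $Q$ where $\mathcal T$ is not a direct sum of sheaves of length one. The fiber of $\phi$ is a disjoint union of products of Springer fibers, so it is paved by affine spaces \cite{spaltenstein}. Its motive is thus a direct sum of motives $\one(-i)[-2i]$, and it suffices to check the claim on realizations. Let $\lambda_1,\lambda_2,\dots$ be the lengths of the indecomposable summands of $\mathcal T$. By Springer theory \cite{bm}, the cohomology of the fiber is the representation of $\sym_k$ induced from the trivial representation of $\prod_j\sym_{\lambda_j}$. It contains the sign character only if all $\lambda_j$ are equal to $1$. This proves the claim.

Now put
$$W_0=q_*(\mathcal S\otimes h^*A).$$
The map $h\circ\phi$ is smooth, hence so is the variety $\tilde Q\times_{D_1}Y$. By the projection formula, $W_0$ is a direct summand of the motive of this variety over $S^{(k)}\times D_0$.

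Over $k\cdot s$, the sheaf $\mathcal T$ is supported at no more than $\deg\pi$ points, and it is locally generated by $r'$ elements. Since $k>r'\deg\pi$, it is not a sum of sheaves of length one. By the claim, (M4) and proper base change, $W_0$ vanishes on $\{k\cdot s\}\times D_0$.

Over the locus of distinct points, Theorem \ref{langlands} shows that a shift of $(\pi_*E)^{(k)}_{\epsilon'}\boxtimes\Aut_E|_{D_0}$ is a direct summand of $(W_0)_l$, for some character $\epsilon'$. We apply Lemma \ref{integrate} to $W_0$ and the perverse shift of $\Aut_E|_{D_0}$, and put $W=\mathrm{pr}_!(W_0\otimes\Kum)$. This motive is pure. It satisfies a) by base change, and b) by the K\"unneth formula.
\end{proof}

\section{Finite dimensionality}

Recall that a Chow motive $M$ is called even if $a_{\sgn}M^{\otimes k}=0$ for some $k$, and odd if $a_1M^{\otimes k}=0$ for some $k$. It is finite dimensional if it is the sum of an even and an odd motive. We use the following results \cite{kimura,andrebourbaki}. Motives of curves are finite dimensional. Finite dimensionality is preserved by direct sums, direct summands and Tate twists, and it can be checked after a finite extension of the base field. Every homologically trivial endomorphism of a finite dimensional motive is nilpotent.

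\begin{prop}\label{affine}
Assume $B$. Let $X$ be a connected smooth projective variety of dimension $d\geq2$ over $\bar\F_q$, and let $U$ be the complement of a very ample divisor. Then there are $k$ and $\epsilon$ such that the correspondence $a_\epsilon\in\CH^{kd}(X^k\times X^k)_\Q$ restricts to zero on $U^k\times U^k$.
\end{prop}

\begin{proof}
Let the divisor be defined by a section $z$ of $\mathcal L$. We use the notation of Section 4, and first work over $\bar K$. Take $\pi:C\to\PP^1$ as in Lemma \ref{curve} b), and let $E$ be an irreducible quotient of the local system on $C$ which extends $\pi^*\V$. It is geometric by Lemma \ref{geometric}, and its rank is at most $r$. Since $k>2cr$, Proposition \ref{hecke} gives a pure motive $W$ and a character $\epsilon'$.

Put $\epsilon=\epsilon'\sgn^d$ and $M=V^{(k)}_\epsilon$, so that $M_l=\V^{(k)}_{\epsilon'}[-kd]$. The map $\V\to\pi_*E$ induces a map $\V^{(k)}_{\epsilon'}\to(\pi_*E)^{(k)}_{\epsilon'}$ which is non-zero at the generic point. Hence Proposition \ref{fixed} applies to $M^\vee\otimes W$ at the generic point of $S^{(k)}$. We obtain a Chow motive $N$ over $\bar K$ and morphisms
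$$M\xrightarrow{\ u\ }W\otimes N\xrightarrow{\ v\ }M$$
at the generic point such that $\tr(vu)\neq0$. By (M1), we can extend $u$ and $v$ to $S^{(k)}$. Then $vu$ vanishes at $k\cdot0$, because $W$ does.

Let $Y=\Y_S^k$. Then $Y\times_{S^{(k)}}Y$ is the union of the translates of $Y\times_{S^k}Y$ under $\sym_k$. By (M1), every endomorphism of $\sigma_*V^{\boxtimes k}$ therefore has the form $\sum_ww\circ\sigma_*f_w$ with $f_w\in\End(V^{\boxtimes k})$. Multiplying by $a_\epsilon$ on both sides, we see that
$$vu=a_\epsilon\circ\sigma_*f$$
for an $\sym_k$-invariant endomorphism $f$ of $V^{\boxtimes k}$ over $S^k_{\bar K}$. This endomorphism has non-zero trace at the generic point, and its fiber $f_0$ at the origin satisfies $a_\epsilon f_0=0$.

Both properties are preserved if we replace $f$ by the sum of its finitely many conjugates under $\Gal(\bar K/K)$. So we may assume that $f$ is defined over $K$. By Lemma \ref{curve} a), $f$ is then a non-zero scalar at the generic point, and by (M5), $f_0$ is the same scalar. We conclude that
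\begin{equation}\label{relation}
a_\epsilon V_0^{\otimes k}=0.
\end{equation}

The open subset $\Y'\subset\Y$ where $y\neq0$ is smooth over all of $\Gamma$. Pull it back to $\Gamma^{\nu+1}$ along the projection $g_0$. On its $2k$-fold fiber power, consider the product of $a_\epsilon$ with the projector of the character $(\chi,\dots,\chi)$. This is a linear combination of graphs of elements of $\mu_m^k\rtimes\sym_k$. By \eqref{relation} it vanishes on the generic fiber, so by (M5) it vanishes over a point with $g_0=z^m$. The fiber of $\Y'$ over $z^m$ is $U\times\mu_m$. On the component $(U\times\{1\})^{2k}$, only the graphs of the elements of $\sym_k$ remain, and the cycle is $m^{-k}a_\epsilon$.
\end{proof}

From now on, motives are Chow motives with rational coefficients over a finite field, and $\LL$ is the Lefschetz motive. The Frobenius endomorphism $F$ commutes with all morphisms \cite{soule}. Let $X$ be smooth, projective and geometrically connected of dimension $d\geq2$, and let $i:H\to X$ be a smooth very ample divisor. We have morphisms
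$$i^*:h(X)\to h(H),\qquad i_*:h(H)\otimes\LL\to h(X).$$

\begin{lemma}\label{boundary}
Assume $B$, and let $f_1,f_2\in\End(h(X))$ satisfy $i^*f_1=0$ and $f_2i_*=0$. Then $f=f_2f_1$ satisfies $a_\epsilon f^{\otimes k}=0$ for some $k$ and $\epsilon$, and $f$ is algebraic over $\Q$.
\end{lemma}

\begin{proof}
Rational Chow groups inject into those over the algebraic closure. So by Proposition \ref{affine}, $a_\epsilon$ is a sum of cycles, each of which is supported on the inverse image of $H$ under one of the $2k$ projections. Such a cycle either factors through $i^*$ in one factor of the source, or through $i_*$ in one factor of the target. Hence
$$a_\epsilon f^{\otimes k}=f_2^{\otimes k}a_\epsilon f_1^{\otimes k}=0.$$
Now take the partial trace over the last $k-1$ factors. A permutation contributes a rational multiple of $f^j$, where $j$ is the length of its cycle through $1$. Each $k$-cycle $w$ contributes $\epsilon(w)f^k/k!$, and these all have the same sign. So we get a polynomial relation of degree $k$ for $f$.
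\end{proof}

By the Lefschetz theorems, the $l$-adic cohomology of $\bar H$ is the orthogonal direct sum of the image of $i^*$ and the vanishing cohomology $H_{van}=\ker i_*\subseteq H^{d-1}(\bar H,\Q_l)$.

\begin{lemma}\label{section}
Assume $B$. There are morphisms $s:h(H)\to h(X)$ and $s':h(X)\to h(H)\otimes\LL$ such that $i^*s$ and $s'i_*$ act on cohomology as the orthogonal projector with kernel $H_{van}$.
\end{lemma}

\begin{proof}
Let $L_X$ and $L_H$ be the Lefschetz operators defined by $H$. In degree $j\leq d-1$, put $s_j=(L_X^{d-j})^{-1}i_*L_H^{d-1-j}$. Then $s_ji^*=1$. Hence $i^*s_j=1$ for $j<d-1$, and $i^*s_{d-1}$ is the required projector. In degree $d-1+j$ with $j>0$, take $L_X^js_{d-1-j}(L_H^j)^{-1}$, which is a right inverse of $i^*$. By $B$, the sum of these maps is induced by a cycle. After averaging over the Galois group, this cycle is defined over the base field. We call it $s$, and let $s'$ be its transpose.
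\end{proof}

\begin{proof}[Proof of Theorem \ref{findim}]
We use induction on $d=\dim X$, and may assume that $d\geq2$. We are free to extend the base field. So we may assume that $X$ is geometrically connected, and that it has a sufficiently general Lefschetz pencil $(H_t)$ of hypersurface sections with a smooth member $H$, all defined over $\F_q$.

By induction, $h(H)$ and $h(H)\otimes\LL$ are finite dimensional. So there is a non-zero polynomial $R$ such that $R(F)$ vanishes on both. Lemma \ref{boundary} with $f_1=f_2=R(F)$ shows that $F$ is algebraic over $\Q$ on $h(X)$. Hence $h(X)$ is a finite direct sum of motives $h(X)_\alpha$. Here the subscript denotes the summand on which the minimal polynomial of the algebraic number $\alpha$, evaluated at $F$, is nilpotent. We fix $\alpha$ and show that $h(X)_\alpha$ is finite dimensional.

We need Deligne's theorem on greatest common divisors \cite[4.5.1]{deligne}, see also \cite{km}. It says that a complex polynomial $\prod(1-\beta_jT)$ divides $\det(1-FT\mid H^{d-1}(\bar X))$, provided that $\prod(1-\beta_j^bT)$ divides the corresponding polynomial of $H^{d-1}(\bar H_t)$ over $\F_{q^b}$ for all $b$ and all smooth members $H_t$ with $t\in\F_{q^b}$. Apply this to $(1-\beta T)\det(1-FT\mid H^{d-1}(\bar X))$. It follows that for every $\beta$ there are $b$ and $t\in\F_{q^b}$ such that $H_t$ is smooth and $\beta^b$ is not an eigenvalue of Frobenius on its vanishing cohomology.

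We take $\beta=\alpha$ if $|\alpha|=q^{(d-1)/2}$, and $\beta=\alpha/q$ otherwise. Then we replace $q$, $\alpha$ and $H$ by $q^b$, $\alpha^b$ and $H_t$, which can only enlarge the summand $h(X)_\alpha$. Since $H_{van}$ is pure of weight $d-1$, now neither $\alpha$ nor $\alpha/q$ is an eigenvalue on $H_{van}$.

Put
$$M=h(X)_\alpha,\qquad N_1=h(H)_\alpha,\qquad N_2=(h(H)\otimes\LL)_\alpha.$$
By Lemma \ref{section}, the endomorphisms $i^*s$ of $N_1$ and $s'i_*$ of $N_2$ are homologically equivalent to the identity. They are therefore invertible, because $N_1$ and $N_2$ are finite dimensional by induction. After modifying $s:N_1\to M$ and $s':M\to N_2$, we may assume that they are the identity.

We apply Lemma \ref{boundary} to the endomorphisms $f_1=1-si^*$ and $f_2=1-i_*s'$ of $M$, extended by zero to $h(X)$. Since $f=f_2f_1$ is algebraic, there is an $f$-stable decomposition $M=M'\oplus M''$ such that $f$ is invertible on $M'$ and nilpotent on $M''$. The relation $a_\epsilon f^{\otimes k}=0$ shows that $M'$ is even or odd. On the other hand, $1-f$ factors through $N_1\oplus N_2$ and is invertible on $M''$. So $M''$ is a direct summand of $N_1\oplus N_2$, and $M$ is finite dimensional.
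\end{proof}

\section{Weil-\'etale cohomology}

Let $X$ and $n$ be as in the introduction. We recall from \cite[Thm. 7.1]{weil} that Weil-\'etale and \'etale cohomology agree with coefficients $\Z/m(n)$, and that
\begin{equation}\label{split}
H^i_W(X,\Z(n))\otimes\Q=H^i_\M(X,\Q(n))\oplus e\cdot H^{i-1}_\M(X,\Q(n)),
\end{equation}
where $e$ generates $H^1_W(\F_q,\Z)$. In particular, $H^i_W(X,\Z(n))$ is torsion for $i>2n+1$.

For a prime $l'$, including $p$, put $H_{l'}=H^{2n}_{cont}(\bar X,\Q_{l'}(n))$. We use the following consequences of the Weil conjectures \cite{km,milne}. The eigenvalue $1$ of Frobenius has multiplicity $\rho_n$ on $H_{l'}$. The $\Z_{l'}$-modules $H^i_{cont}(X,\Z_{l'}(n))$ are finitely generated, and they are finite for $i\neq2n,2n+1$. In these two degrees they are rationally equal to $H_{l'}^{\hat G}$ and $(H_{l'})_{\hat G}$, and $e$ induces the canonical map between these spaces.

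\begin{lemma}\label{pole}
Assume that $2n\leq d$, or assume $B$. If the $l$-primary part of $H^{2n+2}_W(X,\Z(n))$ is finite, then $P(X,n)$ holds.
\end{lemma}

\begin{proof}
The Tate module of $H^{2n+2}_W(X,\Z(n))$ vanishes. So the coefficient sequences give
$$\lim_j H^{2n+1}_W(X,\Z(n))/l^j\cong H^{2n+1}_{cont}(X,\Z_l(n)).$$
By Nakayama's lemma and \eqref{split}, the composition
$$\CH^n(X)\otimes\Q_l\to H_l^{\hat G}\to(H_l)_{\hat G}$$
is surjective. The last two spaces have the same dimension, so the second map is bijective. Hence the generalized eigenspace of $H_l$ for the eigenvalue $1$ is spanned by algebraic classes. The same is true in codimension $d-n$, by the hard Lefschetz isomorphism if $2n\leq d$, and by its algebraic inverse otherwise. Poincar\'e duality pairs the two generalized eigenspaces perfectly, so the intersection pairing has rank $\rho_n$.
\end{proof}

\begin{lemma}\label{criterion}
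Suppose that $P(X,n)$ holds, that $\CH^n(X)_\Q$ has dimension $\rho_n$, and that $H^i_\M(X,\Q(n))=0$ for $i\neq2n$. Then $T(X,n)$, $K(X,n)$ and $L(X,n)$ hold.
\end{lemma}

\begin{proof}
Choose $\rho_n$ cycles $z_i$ of codimension $n$ and $\rho_n$ cycles $z'_j$ of codimension $d-n$ with $\det(z_i\cdot z'_j)\neq0$. For every $l'$, the classes of the $z_i$ in $H_{l'}$ are invariant and linearly independent. So they form a basis of the generalized eigenspace for the eigenvalue $1$. They also form a basis of $\CH^n(X)_\Q$, and $T(X,n)$ follows.

The map $R\Gamma_W(X,\Z(n))\otimes\Z_{l'}\to R\Gamma_{cont}(X,\Z_{l'}(n))$ is always a quasi-isomorphism modulo $l'$. By \eqref{split} and what we have just seen, it is also one rationally. This proves $K(X,n)$.

Let $A^*\subseteq H^*_W(X,\Z(n))$ be the subgroup generated by the $z_i$ and the $ez_i$, and let $C^*$ be the quotient. By $K(X,n)$, the group $C^*\otimes\Z_{l'}$ is finite for every $l'$. It remains to show that it vanishes for almost all $l'$, because then $C^*$ is finite.

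For large $l'$, the groups $H^j_{cont}(\bar X,\Z_{l'}(n))$ are torsion free by Gabber's theorem \cite{gabber}. The characteristic polynomials of Frobenius on them have rational coefficients and do not depend on $l'$. So for large $l'$, the total cohomology is the direct sum of a module on which Frobenius minus the identity is invertible, and a lattice of rank $\rho_n$ in degree $2n$ on which Frobenius acts trivially. If $l'$ does not divide $\det(z_i\cdot z'_j)$, then the $z_i$ are a basis of this lattice. By the Hochschild--Serre spectral sequence, the $z_i$ and $ez_i$ then form a basis of $H^*_{cont}(X,\Z_{l'}(n))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (3) of $T(X,n)$ implies that the cycle map is injective. So parts (1) and (2) show that b) implies a). Both c) and d) imply e), and e) implies a) by Lemma \ref{pole}. It remains to deduce the hypotheses of Lemma \ref{criterion} from a). We follow the argument of Kahn \cite{kahn}.

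By Theorem \ref{findim}, $h(X)$ is finite dimensional, so $F$ is algebraic over $\Q$. Write $h(X)=M\oplus M'$, where $F-q^n$ is nilpotent on $M$ and invertible on $M'$. The Frobenius endomorphism acts on $H^i_\M(X,\Q(n))$ as multiplication by $q^n$ \cite{soule,geisser98}. Hence $M'$ does not contribute to these groups.

The realization of $M$ has dimension $\rho_n$. By a), there are cycles $z_i$ and $z'_j$ as in the proof of Lemma \ref{criterion}. They split off $\rho_n$ copies of $\LL^{\otimes n}$ from $M$. The complement is finite dimensional and has zero realization, so it is zero. Therefore
$$H^i_\M(X,\Q(n))\cong H^{i-2n}_\M(\F_q,\Q(0))^{\rho_n},$$
which has dimension $\rho_n$ for $i=2n$ and vanishes otherwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uncond}]
By hypothesis, the $l$-primary part of $H^{2n+2}_W(X,\Z(n))$ is finite. So $P(X,n)$ holds by Lemma \ref{pole}, and $H_l^{\hat G}$ has dimension $\rho_n$. The other two hypotheses of Lemma \ref{criterion} follow by comparing \eqref{split} to $l$-adic cohomology.
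\end{proof}

\section{Special values, Examples}

Theorem \ref{main} reduces the hypotheses of the special value formulas to a condition on the order of the pole.

\begin{cor}
Assume $B$, and let $0\leq n\leq d$. Then $L(X,n)$ and $L(X,d-n)$ are equivalent. If $P(X,n)$ holds, then
$$\lim_{s\to n}\zeta(X,s)(1-q^{n-s})^{\rho_n}
=\pm\,q^{\chi(X,\mathcal O_X,n)}\cdot R^{-1}\cdot\prod_i|H^i_W(X,\Z(n))_{tor}|^{(-1)^i}.$$
Here $\chi(X,\mathcal O_X,n)=\sum_{i\leq n,\,j}(-1)^{i+j}(n-i)\dim H^j(X,\Omega^i)$, and $R$ is the determinant of the intersection pairing between $H^{2n}_W(X,\Z(n))$ and $H^{2d-2n}_W(X,\Z(d-n))$.
\end{cor}

\begin{proof}
By Poincar\'e duality $\rho_n=\rho_{d-n}$, so $P(X,n)$ and $P(X,d-n)$ are equivalent. Now apply Theorem \ref{main} in both weights, and then \cite[Thm. 9.1]{weil}.
\end{proof}

\begin{cor}
Assume $B$. Then $L(X,n)$ holds in each of the following cases:

a) $\zeta(X,s)$ has no pole at $s=n$;

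b) $n\geq d$;

c) $X$ is a complete intersection of odd dimension in a projective space;

d) $X$ satisfies Tate's conjecture for divisors, and $n\leq1$ or $n\geq d-1$. For $d\leq3$ this covers all $n$.
\end{cor}

\begin{proof}
We check $P(X,n)$. It is clear in case a), which includes $n>d$. It is also clear if $H^{2n}(\bar X,\Q_l)$ and $H^{2d-2n}(\bar X,\Q_l)$ are spanned by algebraic classes. This is the case for $n=0$, for $n=d$, and in c). Tate's conjecture for divisors implies $P(X,1)$ by \cite[Thm. 2.9]{tate}, hence also $P(X,d-1)$.
\end{proof}

Finally, the surjectivity of the cycle map for all varieties implies $B$. So the converse in \cite[Thm. 8.4]{weil} takes the following form.

\begin{cor}
Suppose that part (1) of $T$ holds at the prime $l$ for all smooth projective varieties over $\F_q$ and all weights. Then, for each $X$ and $n$, conjecture $L(X,n)$ holds if and only if $H^{2n}_{cont}(\bar X,\Q_l(n))$ is semi-simple at the eigenvalue $1$.
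\end{cor}

\begin{proof}
Given part (1) in codimensions $n$ and $d-n$, semi-simplicity at $1$ is equivalent to $P(X,n)$ by \cite[Thm. 2.9]{tate}. Now apply Theorem \ref{main}.
\end{proof}

\end{document}
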